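\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\cf}{\operatorname{cf}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\crit}{\operatorname{crit}}
\newcommand{\ZFCm}{\mathrm{ZFC}^-}

\begin{document}

\title{Restrictions of Ultrapower Embeddings to the Core Model and Precipitous Ideals on the First Inaccessible}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a precipitous ideal on the first inaccessible cardinal is equiconsistent with a Woodin cardinal, and so is a forcing which turns the first inaccessible into a singular cardinal. In ZF, if the first inaccessible is measurable, then there is an inner model with a Woodin cardinal.
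\end{abstract}

\section*{Introduction}

Let $\kappa$ be the first inaccessible cardinal. It is very far from being measurable, but it may still have some of the features of a measurable cardinal. We ask for the consistency strength of the following statements:
\begin{enumerate}
\item $\kappa$ carries a precipitous ideal.
\item Some forcing changes the cofinality of $\kappa$ and keeps it a cardinal.
\item In ZF, $\kappa$ is measurable.
\end{enumerate}
A Woodin cardinal suffices for the first two \cite{FMS,Goldring,Larson}. Gitik \cite{Gitik1,Gitik2} showed that for suitable larger inaccessibles much less is needed, even for the precipitousness of the nonstationary ideal: his bounds are stated in terms of repeat points. The first inaccessible remained open, and the lower bounds known to us are all at the level of measures of high Mitchell order. The third statement was proved consistent by Gitik, Hayut and Karagila \cite{GHK}, from a degree of supercompactness. They obtained the lower bound $o(\kappa)\geq\kappa+1$ and asked whether it can be improved; the question is repeated in \cite{MRT}.

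Our main result is the following:

\begin{thm}\label{main}
Assume that there is no inner model with a Woodin cardinal. Let $\kappa$ be weakly inaccessible and not weakly Mahlo. Then:
\begin{enumerate}
\item There is no precipitous ideal on $\kappa$.
\item There is no set-generic extension in which $\kappa$ is a singular cardinal.
\end{enumerate}
\end{thm}

This determines the strength of the first two statements.

\begin{thm}\label{equi}
The following are equiconsistent over ZFC:
\begin{enumerate}
\item There is a Woodin cardinal.
\item The nonstationary ideal on the first inaccessible is precipitous.
\item The first inaccessible carries a precipitous ideal.
\item The first inaccessible is a singular cardinal in some set-generic extension.
\end{enumerate}
\end{thm}

It also answers the question of \cite{GHK} on the lower bound, although we do not determine the exact strength of the third statement.

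\begin{thm}[ZF]\label{zf}
If the first inaccessible cardinal is measurable, then there is an inner model with a Woodin cardinal.
\end{thm}

Part of the proof has a parallel in Gitik and Kaplan \cite{GK}. Working after a nonstationary support iteration of Prikry forcings, they restrict an ultrapower embedding to the ground model, factor the restriction as $k\circ i$, and identify $\crit(k)$ with an element of a Prikry sequence. In the end $k$ is an iterated ultrapower, so its domain and its target have the same subsets of $\crit(k)$.

We consider an arbitrary singular cardinal $\alpha$ which is regular in the core model $K$. We restrict an ultrapower embedding to $K$, factor it at a point which behaves like an element of a Prikry sequence, and prove the same agreement at that point. In \cite{GK} the factor map is controlled by fusion. Here there is no forcing to work with, and we use the square sequences of Schimmerling and Zeman \cite{SZ1,SZ2} instead. The agreement allows us to reflect the regularity of $\alpha$ in an inner model to smaller cardinals. Inside a club of singular cardinals, this produces an infinite descending sequence of ordinals.

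Sequences which diagonalize the clubs of an inner model are due to D\v{z}amonja and Shelah \cite{DS} and to Gitik \cite{Gitik2}. Square sequences which cohere under condensation, and scales obtained from hulls of mice, appear in \cite{DJS,GSS,ABN}.

The paper is organized as follows. Section 1 lists the facts about $K$ which we use. In section 2 we construct the point at which the embedding is factored, and in section 3 we analyze the factorization. Theorem \ref{main} is proved in section 4. Section 5 contains the proofs of theorems \ref{equi} and \ref{zf}, and an application to tree Prikry forcings.

An ideal on $\kappa$ is always proper, $\kappa$-complete, and contains the singletons. $\Lim(C)$ is the set of limit points of $C$. In sections 1--4 we assume that there is no inner model with a Woodin cardinal.

\section{The Core Model}

Let $K=L[E]$ be the core model of Jensen and Steel. We present it in Jensen's indexing, using the translation of \cite{Fuchs}. Levels are indexed by their ordinal heights, and $K|\tau$ is the level of height $\tau$ without its top extender.

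\begin{fact}[\cite{JS}]\label{covering}
$K$ is an iterable extender model, and $(\beta^+)^K=\beta^+$ for every singular cardinal $\beta$. A set-generic extension of $V$ has no inner model with a Woodin cardinal, and its core model is $K$.
\end{fact}

The next fact is a special case of the Condensation Lemma; see \cite{Zeman,SZ2}.

\begin{fact}\label{condensation}
Let $N$ be a level of $K$ with $\rho_\omega(N)=\alpha\in N$. Assume that $X\prec N$, and that $X\cap\alpha=\beta<\alpha$ is a cardinal of $K$. Then the transitive collapse of $X$ is a level of $K$.
\end{fact}

For an uncountable cardinal $\beta$ of $K$, let $\Lambda_\beta$ be the set of $\tau<(\beta^+)^K$ such that $K|\tau$ is a model of $\ZFCm$ whose largest cardinal is $\beta$. The \emph{collapsing level} of $\tau\in\Lambda_\beta$ is the first level of $K$ over which a surjection from $\beta$ onto $\tau$ is definable.

\begin{fact}[Schimmerling--Zeman \cite{SZ1,SZ2}]\label{square}
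In $K$ there are sets $c_\tau$, for $\beta$ as above and $\tau\in\Lambda_\beta$, such that:
\begin{enumerate}
\item $c_\tau\subseteq\Lambda_\beta\cap\tau$ is closed in $\tau$, and $\otp(c_\tau)\leq\beta$. If $\tau$ has uncountable cofinality, then $c_\tau$ is unbounded in $\tau$.
\item If $\sigma$ is a limit point of $c_\tau$ below $\tau$, then $c_\sigma=c_\tau\cap\sigma$.
\item $c_\tau$ is defined from the collapsing level of $\tau$, uniformly in $\beta$ and $\tau$. In particular, a single formula defines $\langle c_\tau\colon\tau\in\Lambda_\beta\cap\rho\rangle$ over $K|\rho$, for every $\beta$ and every $\rho\in\Lambda_\beta$.
\end{enumerate}
\end{fact}

\begin{remark}
Fact \ref{square} describes the sequence which is constructed in \cite{SZ2}. We need the construction, and not only its conclusion that $\square_\beta$ holds, so we comment on two conventions made there.

First, ordinals which index an extender are excluded. An extender indexed at a member of $\Lambda_\beta$ would be superstrong, so nothing is excluded in $K$.

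Second, $\tau$ is taken there from the club of ordinals for which $K|\tau\prec K|(\beta^+)^K$. The definition of $c_\tau$, and the proofs of (1) and (2), involve only the collapsing levels of $\tau$ and of ordinals $\sigma$ with $K|\sigma\prec K|\tau$. They apply as they stand to every $\tau\in\Lambda_\beta$.
\end{remark}

The last fact concerns the restriction of a generic ultrapower embedding to $K$. It is needed only for the first part of theorem \ref{main}.

\begin{fact}[Claverie--Schindler \cite{CS}]\label{generic}
Let $j\colon V\to M\subseteq V[G]$ be a generic ultrapower by a precipitous ideal on $\kappa$. Then $\mathcal P(\kappa)\cap K^M\subseteq K$.
\end{fact}

This is a step in their proof that $(\kappa^+)^K=\kappa^+$. We recall the reason. Let $N$ be a level of $K^M$ with $\rho_\omega(N)=\kappa$. The phalanx $(K^M,N,\kappa)$ is iterable in $M$. As there is no inner model with a Woodin cardinal, its iterability is absolute to $V[G]$. Since $j\restriction K$ is the identity below $\kappa$, iteration trees on $(K,N,\kappa)$ copy to trees on $(K^M,N,\kappa)$. So $(K,N,\kappa)$ is iterable, and by Steel's characterization of the levels of $K$ \cite[\S6]{Steel}, $N$ is a level of $K$.

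\section{Prikry Points}

In this section and the next one, $\alpha$ is a singular cardinal and $\mu=\cf(\alpha)$. By fact \ref{covering}, $\alpha^+=(\alpha^+)^K$. Fix an increasing sequence $\langle\gamma_\nu\colon\nu<\mu\rangle$ cofinal in $\alpha$, and an ultrafilter $u$ on $\mu$ which contains the final segments of $\mu$. ``Almost all $\nu$'' always refers to $u$. For ordinal valued functions on $\mu$, $g<_u h$ means that $g(\nu)<h(\nu)$ for almost all $\nu$. Let $j$ be the ultrapower embedding of $V$ by $u$. We do not assume that its target is well-founded.

\begin{defn}
Let $N$ be a transitive model in which $\alpha$ is regular. A sequence $\delta=\langle\delta_\nu\colon\nu<\mu\rangle$ of ordinals below $\alpha$ is a \textbf{Prikry point} for $N$ if every club $D\subseteq\alpha$ which belongs to $N$ contains $\delta_\nu$ for almost all $\nu$. Equivalently, $[\delta]_u\in j(D)$ for every such $D$.
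\end{defn}

Recall that $h$ is an exact upper bound of a $<_u$-increasing sequence if it is an upper bound, and every $g<_u h$ is $<_u$ some member of the sequence. We use the following theorem of Shelah; see \cite{Kojman,Cummings}.

\begin{fact}\label{eub}
Let $\lambda>\mu^+$ be regular, and let $\langle g_i\colon i<\lambda\rangle$ be $<_u$-increasing. Assume that every $i<\lambda$ of cofinality $\mu^+$ has a cofinal subset $s$ such that, for almost all $\nu$, the sequence $\langle g_{i'}(\nu)\colon i'\in s\rangle$ is strictly increasing. Then there is an exact upper bound $h$ such that $\cf(h(\nu))>\mu$ for all $\nu$.
\end{fact}

The sets $s$ will be provided by the next observation.

\begin{lemma}\label{small}
Every $\tau<\alpha^+$ of cofinality $\mu^+$ has a cofinal subset in $K$ whose cardinality in $K$ is below $\alpha$.
\end{lemma}

\begin{proof}
Since $\alpha^+=(\alpha^+)^K$, we have $\cf^K(\tau)\leq\alpha$. Equality would imply $\cf(\tau)=\cf(\alpha)=\mu$.
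\end{proof}

Given $C\subseteq\alpha$, let $N_C=L_{\alpha^+}[E,C]$. As $\alpha^+$ is regular, $N_C$ is a model of $\ZFCm$, also in the language with a predicate for $E$. It includes $K|\alpha^+$. Thus every set in $N_C$ has cardinality at most $\alpha$ there.

\begin{lemma}\label{point}
If $\alpha$ is regular in $N_C$, then there is a Prikry point for $N_C$.
\end{lemma}

\begin{proof}
Let $\langle B_i\colon i<\alpha^+\rangle$ list the clubs of $\alpha$ which belong to $N_C$, in their order of construction. By recursion, let $D_i$ be the first club in $N_C$ such that $D_i\subseteq B_i$ and, for every $i'<i$, $D_i\setminus\Lim(D_{i'})$ is bounded in $\alpha$. The recursion is definable over $N_C$, so its proper initial segments belong to $N_C$. A suitable club exists at each step, by taking a diagonal intersection in $N_C$.

Set
$$g_i(\nu)=\min\left(D_i\setminus(\gamma_\nu+1)\right).$$
If $i'<i$, then $g_{i'}(\nu)<g_i(\nu)$ as soon as $\gamma_\nu$ bounds $D_i\setminus\Lim(D_{i'})$. So the functions $g_i$ are $<_u$-increasing.

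Assume that $\cf(i)=\mu^+$, and let $s\subseteq i$ be given by lemma \ref{small}. The sequence $\langle D_{i'}\colon i'\in s\rangle$ belongs to $N_C$, where $\alpha$ is regular. Hence one ordinal below $\alpha$ bounds $D_{i''}\setminus\Lim(D_{i'})$ for all $i'<i''$ in $s$. Thus fact \ref{eub} applies.

Let $\delta$ be an exact upper bound with $\cf(\delta_\nu)>\mu$ for all $\nu$. The constant function $\alpha$ is an upper bound, so $\delta_\nu\leq\alpha$ for almost all $\nu$. Since $\cf(\alpha)=\mu$, we may assume that $\delta_\nu<\alpha$ for all $\nu$.

Fix $i$, and assume that $\delta_\nu\notin D_i$ for almost all $\nu$. Then $\sup(D_i\cap\delta_\nu)<\delta_\nu$ for those $\nu$. By exactness, there is $i'>i$ such that
$$\sup(D_i\cap\delta_\nu)<g_{i'}(\nu)<\delta_\nu$$
for almost all $\nu$. But $g_{i'}(\nu)\in D_i$ for all large $\nu$, a contradiction. So $\delta_\nu\in D_i\subseteq B_i$ for almost all $\nu$.
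\end{proof}

\section{The Factorization of $j\restriction K$}

Assume now that $\alpha$ is regular in $K$, and that $\delta$ is a Prikry point for $K$. Denote
$$\Omega=\{\tau\in(\alpha,\alpha^+)\colon K|\tau\prec K|\alpha^+\}.$$
This is a club in $\alpha^+$, it belongs to $K$, and $\Omega\subseteq\Lambda_\alpha$. For $\tau\in\Omega$, let $e_\tau$ be the first bijection in $K$ from $\alpha$ onto $K|\tau$. For $\beta<\alpha$, set
$$X_\tau(\beta)=e_\tau''\beta,\qquad f_\tau(\beta)=\otp(X_\tau(\beta)\cap\tau),\qquad F_\tau(\nu)=f_\tau(\delta_\nu).$$
Our aim in this section is the following:

\begin{thm}\label{trace}
Assume that $g(\nu)<(\delta_\nu^+)^K$ for almost all $\nu$. Then $g<_uF_\tau$ for some $\tau\in\Omega$.
\end{thm}

We begin with the basic properties of the hulls $X_\tau(\beta)$.

\begin{lemma}\label{hulls}
For every $\tau\in\Omega$ there is a club $D\subseteq\alpha$ in $K$ such that, for every $\beta\in D$:
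\begin{enumerate}
\item $\beta$ is a cardinal of $K$, $X_\tau(\beta)\prec K|\tau$ and $X_\tau(\beta)\cap\alpha=\beta$.
\item The transitive collapse $\pi_{\tau,\beta}$ maps $X_\tau(\beta)$ onto $K|f_\tau(\beta)$, and $f_\tau(\beta)\in\Lambda_\beta$.
\item If $\sigma\in\Omega\cap X_\tau(\beta)$, then $\pi_{\tau,\beta}(\sigma)=f_\sigma(\beta)$ and $K|f_\sigma(\beta)\prec K|f_\tau(\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in $K$, where $\alpha$ is inaccessible. Take a level $N$ with $\rho_\omega(N)=\alpha$ which contains $K|\tau$ and $e_\tau$. For a club of cardinals $\beta<\alpha$, there is $X\prec N$ such that $X\cap\alpha=\beta$ and $\alpha,K|\tau,e_\tau\in X$. Then $X\cap K|\tau=X_\tau(\beta)$, which gives (1). By fact \ref{condensation}, $X$ collapses to a level of $K$, and this gives (2).

If $\sigma\in\Omega\cap X_\tau(\beta)$, then $e_\sigma\in X_\tau(\beta)$, because $e_\sigma$ is definable from $\sigma$ in $K|\tau$. Hence $X_\tau(\beta)\cap K|\sigma=X_\sigma(\beta)$, and $\pi_{\tau,\beta}(\sigma)=f_\sigma(\beta)$. Finally,
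$$X_\sigma(\beta)\prec K|\sigma\prec K|\tau,$$
so $X_\sigma(\beta)\prec X_\tau(\beta)$. Applying $\pi_{\tau,\beta}$ gives (3).
\end{proof}

For a given $\tau$, the lemma applies to $\beta=\delta_\nu$ for almost all $\nu$. Also, a subset of $K|\tau$ which belongs to $K$ and has size $<\alpha$ there is included in $X_\tau(\delta_\nu)$ for almost all $\nu$. In particular, $\langle F_\tau\colon\tau\in\Omega\rangle$ is $<_u$-increasing.

\begin{remark}
In the ultrapower, the maps $[\nu\mapsto\pi_{\tau,\delta_\nu}^{-1}]_u$, for $\tau\in\Omega$, combine to a single map $k$. Its range includes $j''(K|\alpha^+)$. So, as in \cite{GK}, we obtain a factorization
$$j\restriction(K|\alpha^+)=k\circ i,\qquad i(\alpha)=[\delta]_u=\crit(k),\qquad i(\tau)=[F_\tau]_u .$$
The domain of $k$ is an initial segment of $j(K)$. Theorem \ref{trace} says that it contains every subset of $\crit(k)$ which belongs to $j(K)$. This is the agreement that would hold if $k$ were an iterated ultrapower.
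\end{remark}

\begin{proof}[Proof of theorem \ref{trace}]
Call $\tau<\alpha^+$ \emph{good} if it is a limit point of $\Omega$ of cofinality $\mu^+$. By lemma \ref{small}, a good $\tau$ has a cofinal subset $s_\tau\subseteq\Omega\cap\tau$ in $K$, of size $<\alpha$ there. For almost all $\nu$ we have $s_\tau\subseteq X_\tau(\delta_\nu)$, and so, by lemma \ref{hulls},
\begin{equation}\label{cont}
\langle F_\sigma(\nu)\colon\sigma\in s_\tau\rangle\mbox{ is strictly increasing and cofinal in }F_\tau(\nu).
\end{equation}
By fact \ref{eub}, $\langle F_\tau\colon\tau\in\Omega\rangle$ has an exact upper bound $\eta=\langle\eta_\nu\colon\nu<\mu\rangle$, where each $\eta_\nu$ has uncountable cofinality.

Assume that the theorem fails for $g$. Then $g$ is an upper bound of the functions $F_\tau$. By exactness, for almost all $\nu$,
$$\delta_\nu<\eta_\nu\leq g(\nu)<(\delta_\nu^+)^K .$$
We will use the sets $c_{\eta_\nu}$ to thread the square sequence of $K$ at $\alpha$.

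\begin{claim}\label{clubs}
Assume that $d_\nu$ is a club in $\eta_\nu$, for almost all $\nu$. Then there are unboundedly many $\tau\in\Omega$ such that $F_\tau(\nu)\in\Lim(d_\nu)$ for almost all $\nu$.
\end{claim}

\begin{proof}
By exactness, for every $\sigma\in\Omega$ there is $\sigma'\in\Omega$ such that, for almost all $\nu$, $d_\nu$ has an element strictly between $F_\sigma(\nu)$ and $F_{\sigma'}(\nu)$. Let $\tau$ be a good ordinal which is closed under $\sigma\mapsto\sigma'$. There are unboundedly many such $\tau$.

Assume that $h(\nu)=\sup(d_\nu\cap F_\tau(\nu))$ is below $F_\tau(\nu)$ for almost all $\nu$. By (\ref{cont}), for almost all $\nu$ there is $\sigma_\nu\in s_\tau$ with $h(\nu)<F_{\sigma_\nu}(\nu)$. Since $\cf(\tau)=\mu^+$, some $\sigma\in s_\tau$ is above all the ordinals $\sigma_\nu$. By (\ref{cont}) again, $h<_uF_\sigma$. But $\sigma'<\tau$, so for almost all $\nu$, $d_\nu$ has an element between $F_\sigma(\nu)$ and $F_\tau(\nu)$. This contradicts the definition of $h$.
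\end{proof}

\begin{claim}\label{local}
For almost all $\nu$, $\eta_\nu\in\Lambda_{\delta_\nu}$.
\end{claim}

\begin{proof}
For $n<\omega$, let $d^n_\nu$ be the set of limit ordinals $\sigma<\eta_\nu$ with $K|\sigma\prec_{\Sigma_n}K|\eta_\nu$. Each $d^n_\nu$ is closed in $\eta_\nu$, and $d^0_\nu$ is unbounded.

Let us argue that, for almost all $\nu$, all the sets $d^n_\nu$ are unbounded. Otherwise, for almost all $\nu$ there is $n(\nu)$ such that $d_\nu=d^{n(\nu)}_\nu$ is unbounded and $d^{n(\nu)+1}_\nu$ is bounded. By exactness and claim \ref{clubs}, there is $\tau\in\Omega$ such that
$$F_\tau(\nu)\in d_\nu\setminus d^{n(\nu)+1}_\nu$$
for almost all $\nu$. For such $\nu$ there is a $\Pi_{n(\nu)}$ formula $\varphi_\nu$, with parameters in $K|F_\tau(\nu)$, such that $\exists w\,\varphi_\nu(w)$ holds in $K|\eta_\nu$ and fails in $K|F_\tau(\nu)$. Pick a witness $w_\nu\in K|\eta_\nu$.

By exactness and claim \ref{clubs} again, there is $\rho\in\Omega$ above $\tau$ such that, for almost all $\nu$, $F_\rho(\nu)\in d_\nu$ and $w_\nu\in K|F_\rho(\nu)$. Then $\varphi_\nu(w_\nu)$ holds in $K|F_\rho(\nu)$. This is impossible, since $K|F_\tau(\nu)\prec K|F_\rho(\nu)$ for almost all $\nu$.

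As $\cf(\eta_\nu)>\omega$, it follows that $\bigcap_n d^n_\nu$ is a club in $\eta_\nu$ for almost all $\nu$. By claim \ref{clubs}, there is $\tau\in\Omega$ such that $K|F_\tau(\nu)\prec K|\eta_\nu$ for almost all $\nu$. Since $F_\tau(\nu)\in\Lambda_{\delta_\nu}$ and $\eta_\nu<(\delta_\nu^+)^K$, we get $\eta_\nu\in\Lambda_{\delta_\nu}$.
\end{proof}

By claim \ref{local} and fact \ref{square}, $c_{\eta_\nu}$ is defined and is a club in $\eta_\nu$, for almost all $\nu$. By claim \ref{clubs}, the set
$$T=\{\tau\in\Omega\colon F_\tau(\nu)\in\Lim(c_{\eta_\nu})\mbox{ for almost all }\nu\}$$
is unbounded in $\alpha^+$.

Let $\sigma<\tau$ be members of $T$, and take $\rho\in\Omega$ above $\tau$. For almost all $\nu$, the coherence of the square sequence at $\delta_\nu$ gives
$$F_\sigma(\nu)\in c_{\eta_\nu}\cap F_\tau(\nu)=c_{F_\tau(\nu)} .$$
Also, for almost all $\nu$, the map
$$\pi_{\rho,\delta_\nu}^{-1}\colon K|F_\rho(\nu)\to K|\rho$$
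is elementary, and sends $F_\sigma(\nu),F_\tau(\nu)$ to $\sigma,\tau$. Fix one $\nu$ with both properties. By clause (3) of fact \ref{square}, $\sigma\in c_\tau$.

Thus $T\cap\tau\subseteq c_\tau$ for every $\tau\in T$. Choosing $\tau\in T$ with $\otp(T\cap\tau)>\alpha$, we contradict $\otp(c_\tau)\leq\alpha$.
\end{proof}

\section{Closed Sets of Singular Cardinals}

We now show that a closed set of singular cardinals, together with $K$, detects the singularity of its own limit points.

\begin{defn}
Let $C$ be a set of ordinals and let $\beta$ be a limit ordinal. We say that $C$ \textbf{singularizes} $\beta$ if there are $a\in\mathcal P(\beta)\cap K$ and $\zeta<(\beta^+)^K$ such that $L_\zeta[a,C\cap\beta]$ contains a cofinal subset of $\beta$ of order type $<\beta$.
\end{defn}

By fact \ref{covering}, this notion is absolute between $V$ and its set-generic extensions.

\begin{lemma}\label{step}
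Let $\alpha$ be a singular cardinal, and let $C$ be closed and unbounded in $\alpha$. Assume that $C$ singularizes each of its limit points below $\alpha$. Then $C$ singularizes $\alpha$.
\end{lemma}

\begin{proof}
Assume otherwise. Recall that $\alpha^+=(\alpha^+)^K$. Each proper initial segment of $K|\alpha^+$ is coded by a subset of $\alpha$ in $K$. Hence each element of $N_C$ belongs to $L_\zeta[a,C]$ for some $a\in\mathcal P(\alpha)\cap K$ and $\zeta<\alpha^+$. So $\alpha$ is regular in $N_C$, and therefore also in $K$. By lemma \ref{point}, there is a Prikry point $\delta$ for $N_C$. It is a Prikry point for $K$ as well.

The set $\Lim(C)\cap\alpha$ is a club in $N_C$. Hence $C$ singularizes $\delta_\nu$ for almost all $\nu$. Choose witnesses $a_\nu,\zeta_\nu$, and choose $g(\nu)<(\delta_\nu^+)^K$ such that both belong to $K|g(\nu)$. By theorem \ref{trace}, there is $\tau\in\Omega$ such that, for almost all $\nu$,
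\begin{equation}\label{caught}
a_\nu,\zeta_\nu\in K|f_\tau(\delta_\nu).
\end{equation}

Take $\rho<\alpha^+$ such that $\mathfrak A=L_\rho[E,C]$ is an elementary submodel of $N_C$ and contains $\alpha$, $C$, $K|\tau$ and $e_\tau$. Then $\mathfrak A\in N_C$. Since $\alpha$ is regular in $N_C$, there is a club $D\subseteq\alpha$ in $N_C$ such that, for every $\beta\in D$, there is $Y\prec\mathfrak A$ with
$$Y\cap\alpha=\beta\quad\mbox{and}\quad\alpha,\ C,\ K|\tau,\ e_\tau\in Y .$$
We may assume that $D$ is included in the club given by lemma \ref{hulls} for $\tau$.

Fix $\nu$ such that $\delta_\nu\in D$ and (\ref{caught}) holds. Let $Y$ be as above for $\beta=\delta_\nu$, and let $\bar{\mathfrak A}$ be its transitive collapse. Then $\bar{\mathfrak A}$ is a model of $\ZFCm$ in which $\delta_\nu$ is regular, and it contains $C\cap\delta_\nu$. Since $Y\cap K|\tau=X_\tau(\delta_\nu)$, it also includes $K|f_\tau(\delta_\nu)$. By (\ref{caught}),
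$$L_{\zeta_\nu}[a_\nu,C\cap\delta_\nu]\subseteq\bar{\mathfrak A}.$$
So $\delta_\nu$ is singular in $\bar{\mathfrak A}$, a contradiction.
\end{proof}

\begin{corollary}\label{closed}
Let $C$ be a set of singular cardinals which is closed in its supremum. Then $C$ singularizes every $\beta\in C\cap\Lim(C)$.
\end{corollary}

\begin{proof}
By induction on $\beta$, applying lemma \ref{step} to $C\cap\beta$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Fix a club $C\subseteq\kappa$ consisting of singular cardinals.

(1) Assume that $j\colon V\to M$ is a generic ultrapower by a precipitous ideal on $\kappa$. Then $\crit(j)=\kappa$, so $j(C)\cap\kappa=C$. In $M$, $j(C)$ is a club in $j(\kappa)$ consisting of singular cardinals, and $\kappa$ is one of its limit points. By elementarity, corollary \ref{closed} holds in $M$. So there is $a\in\mathcal P(\kappa)\cap K^M$ such that $\kappa$ is singular in $L[a,C]$. By fact \ref{generic}, $a\in V$. Hence $\kappa$ is singular in $V$, a contradiction.

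(2) By corollary \ref{closed}, $C$ singularizes each of its limit points below $\kappa$. This remains true in any set-generic extension $V[G]$, even if those points are no longer cardinals. Assume that $\kappa$ is a singular cardinal in $V[G]$. Applying lemma \ref{step} in $V[G]$, we find $a\in K\subseteq V$ such that $\kappa$ is singular in $L[a,C]$. Again, $\kappa$ is singular in $V$, a contradiction.
\end{proof}

\section{Consistency Strength}

We now drop the assumption that there is no inner model with a Woodin cardinal.

\begin{proof}[Proof of theorem \ref{equi}]
Clearly (2) implies (3). The first inaccessible is not weakly Mahlo, because the strong limit cardinals below it form a club of singular cardinals. So, by theorem \ref{main}, each of (3) and (4) implies that there is an inner model with a Woodin cardinal.

The remaining directions are known. Let $\theta$ be a Woodin cardinal, and let $\kappa<\theta$ be the first inaccessible.

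After forcing with $\mathrm{Col}(\kappa,{<}\theta)$, the nonstationary ideal on $\kappa$ is precipitous. This was proved in \cite{FMS} for a supercompact $\theta$, and in \cite{Goldring} for a Woodin $\theta$. The forcing is $\kappa$-closed, so $\kappa$ remains the first inaccessible. This gives (2).

For (4), force with the stationary tower $\mathbb P_{<\theta}$, with the stationary set $\{\xi<\kappa\colon\cf(\xi)=\omega\}$ in the generic filter. The generic embedding $j\colon V\to M$ has critical point $\kappa$, $\cf^M(\kappa)=\omega$, and $M$ is closed under sequences of length $<\theta$ in the extension \cite{Larson}. Thus no bounded subsets of $\kappa$ are added, and $\kappa$ becomes a singular strong limit cardinal.
\end{proof}

We turn to ZF. As in \cite{GHK}, an uncountable cardinal $\kappa$ is inaccessible if no $x\in V_\kappa$ maps cofinally into $\kappa$. It is measurable if it carries a nonprincipal $\kappa$-complete ultrafilter.

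\begin{lemma}[ZF]\label{zflemma}
Assume that $\kappa$ is measurable, and that some club $C\subseteq\kappa$ consists of singular cardinals. Then there is an inner model with a Woodin cardinal.
\end{lemma}

\begin{proof}
Let $U$ witness that $\kappa$ is measurable, and let $W$ be the class of sets which are hereditarily ordinal definable from $U$ and $C$. Then $W$ is a model of ZFC, $C\in W$, and $U\cap W\in W$ witnesses that $\kappa$ is measurable in $W$. So some limit point of $C$ below $\kappa$ is regular in $W$. Let $\alpha$ be the first one.

In $W$, $\alpha$ is weakly inaccessible, and $\Lim(C)\cap\alpha$ is a club of singular cardinals. So $\alpha$ is not weakly Mahlo in $W$.

Since $\alpha\in C$, there is a cofinal $x\subseteq\alpha$ of order type $<\alpha$. By Vop\v{e}nka's theorem, which holds in ZF for sets of ordinals, there is an inner model which contains $x$ and is a set-generic extension of $W$. In this inner model $\alpha$ is a singular cardinal. By theorem \ref{main}, applied in $W$, there is an inner model with a Woodin cardinal.
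\end{proof}

\begin{proof}[Proof of theorem \ref{zf}]
Let $\kappa$ be the first inaccessible, and assume that it is measurable. For an infinite $\gamma<\kappa$, let $\theta(\gamma)$ be the first nonzero ordinal onto which $V_\gamma$ cannot be mapped. The set $\mathcal P(V_\gamma\times V_\gamma)$ belongs to $V_\kappa$ and maps onto $\theta(\gamma)$, by sending prewellorderings to their lengths. So $\theta(\gamma)<\kappa$.

Since $\kappa$ is regular, the uncountable ordinals $\beta<\kappa$ which are closed under $\gamma\mapsto\theta(\gamma)$ form a club $C$, and they are cardinals. No $\beta\in C$ is inaccessible, so some $V_\gamma$ with $\gamma<\beta$ maps cofinally into $\beta$. The range of such a map has order type below $\theta(\gamma)<\beta$. Thus $C$ consists of singular cardinals, and lemma \ref{zflemma} applies.
\end{proof}

Benhamou, Gitik and Hayut \cite{BGH} studied the distributive forcings which are absorbed by a tree Prikry forcing. One of their main examples is the forcing $Q$ which shoots a club through the singular cardinals below $\kappa$, by closed bounded approximations. Their lower bound for this example is a measurable cardinal of high Mitchell order. Theorem \ref{main} gives more.

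\begin{corollary}
Assume that a tree Prikry forcing with $\kappa$-complete ultrafilters on $\kappa$ adds a generic set for $Q$. Then there is an inner model with a Woodin cardinal.
\end{corollary}

\begin{proof}
Let $V[G]$ be the tree Prikry extension, and let $C\in V[G]$ be the generic club. Since $Q$ adds no sequences of ordinals of length $<\kappa$, in $V[C]$ the cardinal $\kappa$ is inaccessible and not Mahlo. $V[G]$ is a set-generic extension of $V[C]$ in which $\kappa$ is a singular cardinal. By theorem \ref{main}, $V[C]$ has an inner model with a Woodin cardinal. By fact \ref{covering}, so does $V$.
\end{proof}

We close with two problems which remain open here. The first is the exact strength of the hypothesis of theorem \ref{zf}. Our proof uses a single cardinal $\alpha$, while the hypothesis provides unboundedly many of them, so we expect that it yields more than one Woodin cardinal. The second is whether the first Mahlo cardinal can become a singular cardinal in a set-generic extension when there is no inner model with a Woodin cardinal.

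\end{document}
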